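\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,bbm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\QIC}{\mathrm{QIC}}
\newcommand{\QCC}{\mathrm{QCC}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}

\begin{document}
\title{One-shot Compression of Interactive Quantum Communication and a Direct Sum Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how far a single run of an interactive quantum protocol can be shortened when it reveals little information. A classical protocol with communication $C$ and information cost $I$ can be simulated with about $\sqrt{CI}$ bits. Braverman, Garg, Ko, Mao and Touchette asked in 2015 whether the same holds for quantum protocols. We show that it does, with no logarithmic loss. An entanglement-assisted protocol that sends $q$ qubits, in any number of rounds, and has quantum information cost $I$ can be simulated within error $\epsilon$ using $O((1+\sqrt{qI})/\epsilon^{2})$ qubits. It can also be simulated using $2^{O((1+I)/\epsilon^{4})}$ qubits, however large $q$ is. The input may be any quantum state. As a consequence we obtain a direct sum theorem for interactive quantum communication: for every relation, $n$ instances cost $\Omega(\sqrt n)$ times as much as one, up to a small change in the error and an additive constant in the cost of one instance. Our main tools are a coherent code based on convex splitting and position-based decoding, and an analytic family of operators that reverses the direction of a message.
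\end{abstract}

\begin{IEEEkeywords}
One-shot coding, interactive compression, quantum information cost, direct sum, convex split, position-based decoding
\end{IEEEkeywords}

\section{Introduction}
\IEEEPARstart{S}{hannon} showed that a message can be shortened to its information content \cite{Shannon}. A conversation is harder to shorten. Each message depends on the previous ones, so the messages cannot be collected into a block, and each may carry far less than one bit of information.

The same difficulty arises when Alice and Bob exchange qubits and share entanglement. It is closely tied to the \emph{direct sum} problem, which asks how much more communication is needed for $n$ instances of a task than for one. We first recall what is known for many copies of a protocol and for a single copy.

\subsection{Many copies, Asymptotic Regime}
Braverman and Rao \cite{BR} proved that the information complexity of a classical task equals its communication cost per copy in the limit of many copies. In the quantum setting, Devetak and Yard \cite{DY} showed that moving a system $C$ to a receiver who holds $B$, while preserving the correlations with a reference $R$, costs $\frac12I(R;C|B)$ qubits per copy. Touchette \cite{Tou} defined the \emph{quantum information cost} of a protocol as the sum of these quantities over its messages, and proved the quantum analogue of the theorem of Braverman and Rao. See \cite{DDPT} for recent work in this regime.

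\subsection{A single copy, One-shot Regime}
The classical model for our work is the following theorem of Barak, Braverman, Chen and Rao.

\begin{theorem}[\cite{BBCR}]\label{thm:bbcr}
A classical protocol with communication $C$ and internal information cost $I$ can be simulated within error $\epsilon$ using $O(\sqrt{CI}\log(C/\epsilon)/\epsilon)$ bits.
\end{theorem}

It implies that $n$ instances cost about $\sqrt n$ times as much as one, up to logarithms. Braverman \cite{Bra} gave a second simulation, whose cost $2^{O(I/\epsilon)}$ does not depend on $C$.

Less is known about quantum protocols. Jain, Radhakrishnan and Sen \cite{JRS} proved a direct sum theorem for one-way protocols, later strengthened to a direct product theorem \cite{JK1}. They also compressed interactive protocols with independent classical inputs, at an exponential cost. Touchette \cite{Tou} treated protocols with a bounded number of rounds by compressing each message with one-shot state redistribution; see \cite{AJWr,ABJNT} for that task and for the single-message bound this approach calls for. The cost of such a scheme grows with the number of rounds, so it gives no saving when the messages are single qubits. For unrestricted interaction, there are direct product theorems in terms of particular lower bound methods \cite{She,JK2}. Braverman, Garg, Ko, Mao and Touchette \cite{BGKMT} showed that the worst-case quantum communication complexity of a Boolean function is at most exponential in its quantum information complexity. They asked whether Theorem~\ref{thm:bbcr} holds for quantum protocols \cite[Open Problem 2.4]{BGKMT}.

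In this paper we answer that question affirmatively. We also prove the quantum counterpart of Braverman's simulation, for arbitrary protocols and inputs. To our knowledge, the resulting direct sum theorem is the first one for general relations in terms of quantum communication complexity itself with no restriction on the rounds.

\subsection{Techniques and Tools}
One step of our proof adapts two tools used in the coding scheme of Salek, Anshu, Hsieh, Jain and Fonollosa \cite{SAHJF}. There the parties share an array of identical states. Convex splitting \cite{ADJ} conceals which position has been used, position-based decoding \cite{AJW} finds it, and the code is finally run in superposition. We use this combination to implement \emph{operators} instead of sending messages. If an operator can be realized by a message from Alice to Bob, and also by a message from Bob to Alice, then such a code realizes it at constant amplitude with no message (Lemma~\ref{lem:code}). A second, coherent convex split disposes of the shared state when the code fails (Lemma~\ref{lem:hide}).

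To produce such operators, we place every message in an analytic family that begins at the true message and ends at a simulation of it running in the opposite direction. For the whole protocol this gives a function on a strip. On one edge all messages go to Bob, and on the other all go to Alice. By Cauchy's theorem, a Gaussian average of this function can be realized in either direction. The difference between a message and its deformed version factors through vectors whose squared norm is bounded by the information in the message (Lemma~\ref{lem:step}). We correct all these differences together by a quantum walk.

Several ingredients come from earlier work. The statement of Lemma~\ref{lem:code} is a form of the operator space Grothendieck inequality \cite{PS,HM,RV}, whose connection to one-way communication is due to \cite{CJPP}. Our proof by a position-based code uses the truncation and iteration scheme of \cite{HM2}. Testing an entangled state by permuting copies of it is due to Harrow and Leung \cite{HL}, and tests with a constant number of terms appear in \cite{AHLNSV}. The analytic family is built from rotated Petz maps \cite{Wil}, and its endpoint is the contraction of Lin, Kim and Hsieh \cite{LKH}. The walk and its analysis follow the state conversion algorithm of \cite{LMRSS}. The final balancing of two costs resembles the query bound of \cite{LL}.

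Section II contains the preliminaries, and Section III states the problem and the results. The compression theorems are proved in Section IV and the direct sum theorem in Section V. Section VI considers the limit of many instances, and Section VII concludes.

\section{Preliminaries}
All Hilbert spaces are finite dimensional, and entropies are in bits. We write $\|\cdot\|$ for the norm of a vector and for the operator norm, and $\re X=(X+X^\dagger)/2$. The letter $c$ and the constants in $O(\cdot)$ denote absolute constants, which may change from line to line. The conditional mutual information is
\[
I(R;C|B)=H(RB)+H(BC)-H(B)-H(RBC).
\]
It obeys the chain rule, and it lies in $[0,2]$ when $C$ is a qubit.

A \emph{bipartite space} is a space $\cH=A\otimes B$ whose factors belong to Alice and Bob. Operators between bipartite spaces act as the identity on the reference $R$. We regard a direct sum $\bigoplus_k A_k\otimes B_k$ as a subspace of the \emph{enveloping} bipartite space $(\bigoplus_kA_k)\otimes(\bigoplus_kB_k)$, so both parties hold the label $k$. Operators on a direct sum are extended by zero to the enveloping space.

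\begin{definition}[Simple operators]
An operator between bipartite spaces is \emph{$K$-simple} if it is a sum of at most $K$ products $a\otimes b$ with $\|a\|,\|b\|\le1$.
\end{definition}

\begin{definition}[One-way norms]
For $X:A\otimes B\to A'\otimes B'$, let
\begin{align*}
\|X\|_{\to}&=\inf\Big\|\sum_ja_j^\dagger a_j\Big\|^{1/2}\Big\|\sum_jb_jb_j^\dagger\Big\|^{1/2},&
\|X\|_{\leftarrow}&=\inf\Big\|\sum_ja_ja_j^\dagger\Big\|^{1/2}\Big\|\sum_jb_j^\dagger b_j\Big\|^{1/2},
\end{align*}
where the infima are over all finite decompositions $X=\sum_ja_j\otimes b_j$. Put $\|X\|_*=\max\{\|X\|_\to,\|X\|_\leftarrow\}$.
\end{definition}

These are the Haagerup tensor norm and its transpose. In the first one, Alice applies $\sum_ja_j\otimes\ket j$ and sends the index to Bob, who applies $\sum_jb_j\otimes\bra j$. The next three facts are standard, and we prove them in the appendix for completeness.

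\begin{fact}[Calculus of the norms]\label{f:norm}
Each of $\|\cdot\|_\to$, $\|\cdot\|_\leftarrow$ and $\|\cdot\|_*$ is a submultiplicative norm that dominates the operator norm and agrees with it on products $a\otimes b$. Moreover $\|X^\dagger\|_\to=\|X\|_\leftarrow$. If operators $X_k$ have norm at most one in one of the three norms, then so does $\bigoplus_kX_k$. If also $\sum_k|c_k|^2\le1$, then so do the block column and the block row with entries $c_kX_k$, whenever they are defined.
\end{fact}

\begin{fact}[A common decomposition, cf.\ \cite{PS,HM}]\label{f:weights}
If $\|X\|_*<1$, then there are a decomposition $X=\sum_{j=1}^ma_j\otimes b_j$ and weights $w_j>0$ such that each of
\[
\sum_jw_ja_j^\dagger a_j,\qquad \sum_jw_j^{-1}a_ja_j^\dagger,\qquad
\sum_jw_jb_j^\dagger b_j,\qquad \sum_jw_j^{-1}b_jb_j^\dagger
\]
is at most $\one$.
\end{fact}

Let $\Sigma=\{s\in\mathbb C:0\le\re s\le\frac12\}$. For real $r\ne\pm1$, let $\zeta(r)$ be the boundary point of $\Sigma$ with $\cot\pi\zeta(r)=\ii r$.

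\begin{fact}[Schwarz formula on the strip]\label{f:schwarz}
Let $\Gamma$ be an entire matrix function that is bounded on $\Sigma$, with $\Gamma(0)=0$ and $\Gamma'(0)$ Hermitian. Put $D(r)=\re\Gamma(\zeta(r))$. Then, for $0<\re s<\frac12$,
\[
\Gamma(s)=\frac1\pi\int_{\mathbb R}\frac{D(r)}{\cot\pi s-\ii r}\,dr,\qquad\text{and}\qquad
\int_{\mathbb R}D(r)\,dr=\Gamma'(0).
\]
\end{fact}

\section{Problem Statement And Main Results}
The input is a known pure state of Alice, Bob and an inaccessible reference $R$. Classical inputs with distribution $\mu$ are represented by
\begin{equation}\label{eq:input}
\sum_{x,y}\sqrt{\mu(x,y)}\,\ket x_A\ket y_B\ket{x,y}_R .
\end{equation}

\begin{definition}[Protocol and information cost \cite{Tou}]
In a protocol $\mathcal P$ with communication $q$, the parties first append to the input an arbitrary bipartite pure state. This gives a unit vector $\psi_0\in\cH_0\otimes R$. Step $\ell\in\{1,\dots,q\}$ consists of local unitaries, the transfer of one qubit $C_\ell$ in a direction fixed in advance, and further local unitaries. It is a unitary $S_\ell:\cH_{\ell-1}\to\cH_\ell$, and we put $\psi_\ell=S_\ell\psi_{\ell-1}$. At the end each party outputs a part of its system. The quantum information cost on the given input is
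\[
\QIC(\mathcal P)=\frac12\sum_{\ell=1}^qI_\ell,\qquad I_\ell=I(R;C_\ell\,|\,\text{the receiver's system}),
\]
where $I_\ell$ is evaluated while $C_\ell$ is in transit. Another protocol \emph{simulates $\mathcal P$ within error $\epsilon$} if the two joint states of the outputs and $R$ have trace distance at most $\epsilon$.
\end{definition}

Measurements and shared randomness are included by purification. Longer messages are sent one qubit at a time, which by the chain rule does not change the information cost.

\begin{theorem}[Achievability]\label{thm:main}
Let $\mathcal P$ have communication $q$ and quantum information cost $I$ on a given input. For every $\epsilon\in(0,1)$, it can be simulated on that input within error $\epsilon$ by a protocol with communication at most
\[
\frac{c}{\epsilon^2}\big(1+\sqrt{qI}\,\big).
\]
\end{theorem}

\begin{theorem}[Achievability, independent of the length]\label{thm:exp}
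In the same setting, $\mathcal P$ can be simulated within error $\epsilon$ by a protocol with communication at most $2^{c(1+I)/\epsilon^4}$.
\end{theorem}

Both simulations reproduce the entire pure state $\psi_q$.

Let $f$ be a relation between finite sets of inputs $(x,y)$ and outputs. Write $\QCC_\epsilon(f)$ for the least communication of a protocol that, on every input, gives a valid output with probability at least $1-\epsilon$. Write $\QCC_\epsilon(f^n)$ for the same quantity for $n$ instances, where each output separately must be valid with probability at least $1-\epsilon$. Requiring all outputs to be valid together can only increase it. A superscript $\mu$ or $\mu^n$ means that the error is averaged over that input distribution.

\begin{theorem}[Converse: direct sum]\label{thm:ds}
For every relation $f$, every $n\ge1$ and all $\epsilon,\delta\in(0,1)$,
\[
\QCC_\epsilon(f^n)\ \ge\ \sqrt n\,\Big(\frac{\delta^2}{c}\,\QCC_{\epsilon+\delta}(f)-1\Big).
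\]
For every $\mu$, the same inequality holds between $\QCC^{\mu^n}_\epsilon(f^n)$ and $\QCC^\mu_{\epsilon+\delta}(f)$.
\end{theorem}

For a total or partial function, the worst-case error can be reduced by repetition. Hence $\QCC_{1/3}(f^n)=\Omega(\sqrt n\,\QCC_{1/3}(f))$ as soon as $\QCC_{1/3}(f)$ exceeds an absolute constant.

\section{Achievability}
The new protocol does not follow the old one message by message. It converts $\psi_0$ into $\psi_q$ by using a system of linear equations that links them. We first describe the protocol for a given system, and then construct the system.

\subsection{Protocol description}
\begin{definition}[Certificate]
Let $\psi\in\cH\otimes R$ and $\psi'\in\cH'\otimes R$ be unit vectors. A \emph{certificate} for $\psi\to\psi'$ of \emph{size} $W\ge1$ and \emph{residual} $\gamma$ consists of bipartite spaces $\mathcal X,\mathcal Y$, an operator $\cA:\cH\oplus\mathcal X\to\cH'\oplus\mathcal Y$, and vectors $x\in\mathcal X\otimes R$, $y\in\mathcal Y\otimes R$ with $\|x\|^2,\|y\|^2\le W$, such that
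\[
\|\cA(\psi,x)-(\psi',0)\|\le\gamma,\qquad \|\cA^\dagger(\psi',y)-(\psi,0)\|\le\gamma .
\]
We call the certificate $K$-simple if $\cA$ is.
\end{definition}

The vectors $x$ and $y$ occur only in the analysis. The parties never prepare them.

\begin{lemma}\label{lem:walk}
Let $\epsilon\in(0,1)$. If $\psi\to\psi'$ has a $K$-simple certificate of size $W$ and residual $\gamma\le\epsilon^2/\sqrt W$, then $\psi$ can be converted into $\psi'$ within trace distance $9\epsilon$ using $O(KW\log(2K)/\epsilon^2)$ qubits.
\end{lemma}

\begin{IEEEproof}
Put $\kappa=\epsilon/\sqrt W$, $K'=2K+1$ and $d=\lceil K'W/\epsilon^2\rceil$. Define the $K'$-simple operator
\[
\mathcal B:\cH\oplus\cH'\oplus\mathcal X\to\cH'\oplus\mathcal Y,\qquad
\mathcal B(\xi,\xi',\xi'')=\cA(\kappa\xi,\xi'')-(\kappa\xi',0).
\]
We implement it as a linear combination of unitaries \cite{CW}. Alice prepares a uniform superposition over the $K'$ terms and sends Bob a copy of the index. Each party applies a unitary dilation of its factor in that term. Bob returns the copy, and Alice reverses her preparation. This unitary $U$ costs $O(\log K')$ qubits and satisfies $\Pi''U\Pi=\mathcal B/K'$. Here $\Pi$ and $\Pi''$ are products of local projectors, whose ranges we identify with the enveloping input and output spaces, with all ancillas in their initial states. The reflection about a product of local projectors costs two qubits. So the unitary
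\[
\mathcal W=(2\Pi-\one)(\one-2\Pi'),\qquad \Pi'=U^\dagger\Pi''U,
\]
and its inverse cost $O(\log K')$ qubits.

The parties embed their input as $(\psi,0,0)$, and Alice prepares a counter in the state $\ket+=d^{-1/2}\sum_{k=0}^{d-1}\ket k$. They apply
\[
\mathcal V=\mathcal C^\dagger\,(2\ket+\bra+-\one)\,\mathcal C,\qquad \mathcal C=\sum_{k=0}^{d-1}\ket k\bra k\otimes\mathcal W^k,
\]
and output the summand $\cH'$. Bob holds a copy of the counter during $\mathcal C$ and $\mathcal C^\dagger$, so all controls are local. The total communication is $O(d\log K')$.

For the error analysis put $\psi_\pm=(\psi,\pm\psi',0)$. The vector $\chi=(\psi,\psi',\kappa x)$ lies in the range of $\Pi$, is within $\epsilon$ of $\psi_+$, and has $\|\mathcal B\chi\|\le\kappa\gamma$. Thus $\|\mathcal W\chi-\chi\|\le2\kappa\gamma/K'$, and for $k<d$,
\[
\|\mathcal W^k\psi_+-\psi_+\|\le2\epsilon+2d\kappa\gamma/K'\le6\epsilon .
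\]
Therefore $\mathcal V$ moves $\ket+\otimes\psi_+$ by at most $12\epsilon$.

The vector $\chi'=(K'/\kappa)U^\dagger(\psi',y)$ lies in the range of $\Pi'$, so $(\one-\mathcal W)\chi'=2\Pi\chi'$. Also, $\Pi\chi'=\kappa^{-1}\mathcal B^\dagger(\psi',y)$ is within $\gamma/\kappa\le\epsilon$ of $\psi_-$. A telescoping sum gives
\[
\Big\|\frac1d\sum_{k=0}^{d-1}\mathcal W^k\psi_-\Big\|\le\frac{\|\chi'\|}{d}+\epsilon\le\frac{K'\sqrt{2W}}{\kappa d}+\epsilon\le3\epsilon .
\]
Therefore $\mathcal V$ maps $\ket+\otimes\psi_-$ to its negative within $6\epsilon$. It follows that $(\psi,0,0)=(\psi_++\psi_-)/2$ is mapped to $(\psi_+-\psi_-)/2=(0,\psi',0)$ within $9\epsilon$ in norm, and hence in trace distance.
\end{IEEEproof}

\subsection{Achievability Proof}
The first two steps show that a certificate with bounded $*$-norm can be made simple. The remaining steps construct such certificates.

\subsubsection{A position-based code for operators}
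\begin{lemma}\label{lem:code}
Let $X:A\otimes B\to A'\otimes B'$ have $\|X\|_*<1$, and let $\gamma>0$. There are a unit vector $\Omega\in E_A\otimes E_B$ and a product operator $Z=Z_A\otimes Z_B$, with $Z_A:AE_A\to A'E_A$ and $Z_B:BE_B\to B'E_B$, such that
\[
\|Z\|\le144,\qquad \|X-\bra\Omega Z\ket\Omega\|\le\gamma .
\]
\end{lemma}

\begin{IEEEproof}
Take the decomposition of Fact~\ref{f:weights} and a positive integer $N\ge\sum_jw_j^2$. Each party has $N$ registers, called positions, with basis $\ket0,\ket1,\dots,\ket m,\ket\bot$. Put
\[
\theta=\sqrt{p_0}\,\ket{00}+\sum_{j=1}^m\frac{w_j}{\sqrt N}\ket{jj},\qquad
\Theta=\theta^{\otimes N},\qquad \Theta'=\frac1{\sqrt N}\sum_{n=1}^N\Theta_n .
\]
Here $p_0$ normalizes $\theta$, and $\Theta_n$ is $\Theta$ with position $n$ replaced by $\ket{\bot\bot}$. We also write $\Theta,\Theta_n,\Theta'$ for the isometries that append these vectors. Alice's operator selects a position in superposition and marks it:
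\[
Y_A=\sum_{n=1}^NY_n,\qquad Y_n=\sum_{j=1}^mw_j^{-1/2}a_j\otimes\ket\bot\bra j_n .
\]
Bob's operator $Y_B$ is defined in the same way from the $b_j$. Only terms in which both parties mark the same position overlap with $\Theta'$, and so
\begin{equation}\label{eq:exact}
\bra{\Theta'}Y_A\otimes Y_B\ket\Theta=X .
\end{equation}
By Fact~\ref{f:weights},
\begin{equation}\label{eq:onepos}
\|Y_n\|\le1,\qquad \bar h:=\bra\theta Y_n^\dagger Y_n\ket\theta\le\one/N .
\end{equation}

\emph{Convex splitting.} Since $\Theta$ contains no mark, $Y_A^\dagger Y_A\Theta=\sum_nh_n\Theta$, where $h_n=Y_n^\dagger Y_n$. Hence $\|Y_A\Theta\|\le1$. The positions are independent and $h_n^2\le h_n$, so
\[
\|Y_A^\dagger Y_A\Theta\|^2\le\|N(N-1)\bar h^2+N\bar h\|\le2 .
\]

\emph{Position-based decoding.} Alice's operators do not move Bob's mark, so their images of different $\Theta_n$ are orthogonal. We have $Y_A^\dagger\Theta_n=Y_n^\dagger\Theta_n$, which gives $\|Y_A^\dagger\Theta'\|\le1$. In the sum $Y_AY_A^\dagger\Theta_n=\sum_{n'}Y_{n'}Y_n^\dagger\Theta_n$ the terms have orthogonal ranges, because Alice's mark is at $n'$. The correct position $n'=n$ contributes at most $1$ to the squared norm. A wrong position is still in the state $\theta$, so by \eqref{eq:onepos} it contributes at most $1/N$. Thus
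\[
\|Y_AY_A^\dagger\Theta'\|^2\le2 .
\]
By symmetry, the same four bounds hold for $Y_B$.

\emph{Truncation.} For $Y=Y_A$ or $Y_B$, write $Y=Y^\flat+Y^\sharp$, where $Y^\flat$ keeps the singular values that are at most $6$. Then $Y^{\sharp\dagger}Y^\sharp\le(Y^\dagger Y)^2/36$ and $Y^\sharp Y^{\sharp\dagger}\le(YY^\dagger)^2/36$. Consequently
\[
\|Y^\sharp\Theta\|,\ \|Y^{\sharp\dagger}\Theta'\|\le\sqrt2/6,\qquad \|Y^\flat\Theta\|,\ \|Y^{\flat\dagger}\Theta'\|\le1 .
\]
For any operators $U$ of Alice and $V$ of Bob,
\[
\|\bra{\Theta'}U\otimes V\ket\Theta\|_\to\le\|U\Theta\|\,\|V^\dagger\Theta'\|,\qquad
\|\bra{\Theta'}U\otimes V\ket\Theta\|_\leftarrow\le\|U^\dagger\Theta'\|\,\|V\Theta\| .
\]
The first bound comes from the decomposition $\sum_j\bra{e_j}U\ket\Theta\otimes\bra{\Theta'}V\ket{e_j}$, where $(e_j)$ is an orthonormal basis of the position registers of both parties. The second is symmetric. Applying them to $Y_A^\sharp\otimes Y_B+Y_A^\flat\otimes Y_B^\sharp$ and using \eqref{eq:exact}, we get
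\[
\|X-\bra{\Theta'}Y_A^\flat\otimes Y_B^\flat\ket\Theta\|_*\le\sqrt2/3<1/2 .
\]

\emph{Iteration.} Repeat the construction on twice the remainder. After $L$ stages, $X$ is within $2^{-L}$ of
\[
\sum_{k=0}^{L-1}2^{-k}\bra{\Theta'^{(k)}}Y^\flat_{A,k}\otimes Y^\flat_{B,k}\ket{\Theta^{(k)}} .
\]
Let $\Omega=\lambda\bigoplus_k2^{-k/2}(\Theta^{(k)}\oplus\Theta'^{(k)})$, where $\lambda\ge\frac12$ normalizes the vector. Let $Z_A$ act as $Y^\flat_{A,k}/\lambda$ from the first summand with label $k$ to the second, and as zero on the second. Define $Z_B$ likewise. Then $\|Z_A\|,\|Z_B\|\le12$, and $\bra\Omega Z\ket\Omega$ is the displayed sum. Choose $L$ with $2^{-L}\le\gamma$.
\end{IEEEproof}

\subsubsection{Hiding a disturbed copy}
The operator $Z$ may disturb $\Omega$. We deal with this by a coherent convex split, which spreads the disturbed copy over many positions.

\begin{lemma}\label{lem:hide}
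Suppose that $\psi\to\psi'$ has a certificate of size $W$ and residual $\gamma\in(0,1]$ with $\|\cA\|_*<b$, where $b\ge1$. Then each of the following holds for some bipartite unit vector $\Xi$.
\begin{enumerate}
\item[(a)] $\psi\otimes\Xi\to\psi'\otimes\Xi$ has an $O(b)$-simple certificate of size $O(b^2W)$ and residual $2\gamma$.
\item[(b)] $\psi\otimes\Xi\to\psi'\otimes\Xi$ has an $O(b^2W/\gamma^2)$-simple certificate of size $W$ and residual $2\gamma$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
Put $\mathcal I=\cH\oplus\mathcal X$ and $\mathcal O=\cH'\oplus\mathcal Y$. Apply Lemma~\ref{lem:code} to $\cA/b$, multiply the resulting operator by $b$, and keep only its four blocks from $\mathcal I$ to $\mathcal O$. This gives $\Omega$ and an operator $Z$ with $\|Z\|\le144b$ that is a sum of four products, each of norm at most $144b$. We choose the accuracy so that $\cA_0=\bra\Omega Z\ket\Omega$ has residual at most $3\gamma/2$ with the same $x,y$.

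Let $\Xi=\Omega^{\otimes n}$, with positions indexed by $\mathbb Z_n$, and let $Z_p$ be $Z$ acting with position $p$. For $\xi=(\psi,x)$,
\[
Z_p(\xi\otimes\Xi)=\cA_0\xi\otimes\Xi+e_p,\qquad \|e_p\|\le144b\sqrt{2W},
\]
where $e_p$ is orthogonal to $\Omega$ in position $p$ and equals $\Omega$ in every other position. In particular the $e_p$ are mutually orthogonal. The same statements hold for $Z_p^\dagger$, $\cA_0^\dagger$ and $(\psi',y)$.

For (b), use the operator $\frac1n\sum_pZ_p$ with the vectors $x\otimes\Xi$ and $y\otimes\Xi$. The additional residual is at most $144b\sqrt{2W/n}$. This is at most $\gamma/2$ for a suitable $n=O(b^2W/\gamma^2)$, and the operator is then $4n$-simple.

For (a), take $n=2^L+1$. For $j=0,1$, let $\pi_j$ move the copy in position $p$ to position $2p+j$. Since $n$ is odd, these are permutations, and they are product unitaries. Put $\Lambda=(\pi_0+\pi_1)/2$. Both $\Lambda$ and $\Lambda^\dagger$ fix $\Xi$, and for $k\le L$,
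\[
\Lambda^ke_0=2^{-k}\sum_{p=0}^{2^k-1}e_p,\qquad \|\Lambda^ke_0\|=2^{-k/2}\|e_0\| .
\]
Thus $s=-\sum_{k<L}\Lambda^ke_0$ satisfies $\|s\|\le4\|e_0\|$ and $e_0+(\one-\Lambda)s=\Lambda^Le_0$. Consider the $O(b)$-simple operator
\[
\cA'=\begin{pmatrix}Z_0&\one-\Lambda\\ \one-\Lambda^\dagger&0\end{pmatrix}
\]
from $\mathcal I\oplus\mathcal O$ to $\mathcal O\oplus\mathcal I$, each tensored with the $n$ positions. We have
\[
\cA'(\xi\otimes\Xi,\,s)=(\cA_0\xi\otimes\Xi+\Lambda^Le_0,\ 0).
\]
So $(x\otimes\Xi,s)$ serves as the new $x$, and its squared norm is $O(b^2W)$. The adjoint of $\cA'$ has the same form with $Z_0^\dagger$ in place of $Z_0$, so the new $y$ is obtained in the same way. For large $L$ the additional residual is at most $\gamma/2$.
\end{IEEEproof}

\subsubsection{Reversing one message}
The next definition describes an operator of the form $P^\dagger M^{-1}Q$ whose intermediate vectors are short when it is read in either direction.

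\begin{definition}[Light operators]
An operator $E:\cH\to\cH'$ is \emph{$J$-light} for a pair of vectors $(\psi,\psi')$ if there are a bipartite space $\mathcal L$, operators $Q:\cH\to\mathcal L$, $P:\cH'\to\mathcal L$, $M:\mathcal L\to\mathcal L$ of $*$-norm at most one, and vectors $v,v'\in\mathcal L\otimes R$ with $\|v\|^2,\|v'\|^2\le J$, such that
\[
Mv=Q\psi,\qquad P^\dagger v=E\psi,\qquad M^\dagger v'=P\psi',\qquad Q^\dagger v'=E^\dagger\psi' .
\]
\end{definition}

\begin{lemma}\label{lem:step}
Let $S:(AC)\otimes B\to A\otimes(BC)$ transfer the qubit $C$ from Alice to Bob. Let $\psi$ be a pure state of $ABCR$, and let $J>I(R;C|B)_\psi$. There is an operator function $F(s)$, which is a finite sum of constant operators times functions $e^{\lambda s}$ with $\lambda\in\mathbb R$, such that:
\begin{enumerate}
\item[(a)] $\|F(\ii t)\|_\to\le1$ and $\|F(\frac12+\ii t)\|_\leftarrow\le1$ for real $t$, and $\|F(s)\|\le1$ on $\Sigma$;
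\item[(b)] $F(0)=S$ and $F'(0)=-S\hat I$, where $\hat I$ is Hermitian and $\bra\psi\hat I\ket\psi\le J$;
\item[(c)] for real $u$, the operator $\big(S-F(\frac14+\ii u)\big)/(18\cosh2\pi u)$ is $J$-light for $(\psi,S\psi)$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
For small $\tau>0$, put $\alpha_{AC}=\psi_{AC}+\tau\one$ and $\beta_{BC}=\psi_{BC}+\tau\one$, where $\psi_{AC},\psi_{BC}$ are the marginal states. Let $\alpha_A,\beta_B$ be their partial traces over $C$. Define
\[
F(s)=\sum_{j=0}^1a_j(s)\otimes b_j(s),\qquad
a_j(s)=\alpha_A^{-s}\bra j_C\,\alpha_{AC}^{s},\qquad b_j(s)=\beta_{BC}^{s}\ket j_C\,\beta_B^{-s}.
\]
On $\re s=0$ the powers are unitary, so $\sum_ja_j^\dagger a_j=\one$ and $\sum_jb_jb_j^\dagger=\one$. On $\re s=\frac12$,
\[
\sum_ja_ja_j^\dagger=\alpha_A^{-s}\alpha_A\alpha_A^{-\bar s}=\one,\qquad
\sum_jb_j^\dagger b_j=\beta_B^{-\bar s}\beta_B\beta_B^{-s}=\one .
\]
These identities and the three-lines theorem give (a).

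Clearly $F(0)=S$. Differentiation gives
$\hat I=\ln\alpha_A-\ln\alpha_{AC}+\ln\beta_B-\ln\beta_{BC}$.
As $\tau\to0$, its expectation tends to
\[
\ln2\cdot[H(AC)-H(A)+H(BC)-H(B)]=\ln2\cdot I(R;C|B),
\]
because $\psi$ is pure. So (b) holds for small $\tau$.

For (c), we first write $F(\zeta)=U^\dagger V$ with isometries $U,V$ at each boundary point $\zeta$ of $\Sigma$. With a new qubit $\ket j$ held by Alice, take
\begin{align*}
V&=\textstyle\sum_j\ket j\otimes a_j\otimes\one,& U&=\textstyle\sum_j\ket j\otimes\one\otimes b_j^\dagger&&\text{if }\re\zeta=0,\\
V&=\textstyle\sum_j\ket j\otimes\one\otimes b_j,& U&=\textstyle\sum_j\ket j\otimes a_j^\dagger\otimes\one&&\text{if }\re\zeta=\tfrac12 .
\end{align*}
The operators $U,V,S$ are $2$-simple. Hence, at $\zeta=\zeta(r)$,
\[
Q_r=(US-V)/6,\qquad P_r=Q_rS^\dagger=(U-VS^\dagger)/6
\]
have $*$-norm at most one. Apply Fact~\ref{f:schwarz} to $\Gamma(s)=\one-S^\dagger F(s)$. Expanding the square shows that $Q_r^\dagger Q_r=D(r)/18$, and so $P_r^\dagger Q_r=SD(r)/18$. The function $n(r)=\bra\psi D(r)\ket\psi$ is nonnegative, and $\int n(r)\,dr\le J$ by (b).

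Let $\omega=\cot\pi(\frac14+\ii u)$, whose real part is $\rho=1/\cosh2\pi u\le1$. Define a probability measure and a function of modulus at least one by
\[
d\mu(r)=\frac{\rho\,dr}{\pi|\omega-\ii r|^2},\qquad m(r)=\frac{\overline{\omega-\ii r}}{\rho}.
\]
Fact~\ref{f:schwarz} now gives
\[
S-F(\tfrac14+\ii u)=\int m(r)SD(r)\,d\mu(r),\qquad \int|m(r)|^2n(r)\,d\mu(r)\le\frac{J}{\pi\rho}.
\]
The mean of an integrable random vector in a finite-dimensional space is a convex combination of finitely many of its values. We may therefore replace $\mu$ by a finitely supported probability measure $(\mu_r)$ without changing either integral. Let $Q$ and $P$ be the columns with entries $\sqrt{\rho\mu_r}\,Q_r$ and $\sqrt{\rho\mu_r}\,P_r$. Let $M=\bigoplus_rm(r)^{-1}\one$, and put
\[
v=\big(\sqrt{\rho\mu_r}\,m(r)\,Q_r\psi\big)_r,\qquad v'=\big(\sqrt{\rho\mu_r}\,\overline{m(r)}\,Q_r\psi\big)_r .
\]
The three operators have $*$-norm at most one by Fact~\ref{f:norm}. Since $P_rS\psi=Q_r\psi$, the four required equations hold for
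\[
E=\rho\sum_r\mu_rm(r)P_r^\dagger Q_r=\frac\rho{18}\big(S-F(\tfrac14+\ii u)\big).
\]
Finally, $\|v\|^2=\|v'\|^2=\frac\rho{18}\sum_r\mu_r|m(r)|^2n(r)\le J$.
\end{IEEEproof}

The conclusions survive composition with local unitaries. For a qubit sent by Bob they hold with the two arrows in (a) exchanged. From now on assume $q\ge1$, and let $F_\ell$ be the function obtained for the step $S_\ell$ and the state $\psi_{\ell-1}$, with $J_\ell=I_\ell+q^{-2}$. Put
\begin{equation}\label{eq:J}
J=\sum_{\ell=1}^qJ_\ell=2I+1/q\le3q .
\end{equation}

\subsubsection{The whole conversation, proof of Theorem~\ref{thm:main}}
Let $\cH=\bigoplus_{\ell=0}^q\cH_\ell$, with inclusions $\iota_\ell:\cH_\ell\to\cH$. Let $\Psi=(\psi_0,\dots,\psi_q)$. Let $\mathcal S$ act as $S_\ell$ from $\cH_{\ell-1}$ to $\cH_\ell$, and as zero on $\cH_q$. Then
\begin{equation}\label{eq:history}
\|\Psi\|^2=q+1,\qquad(\one-\mathcal S)\Psi=\iota_0\psi_0,\qquad(\one-\mathcal S^\dagger)\Psi=\iota_q\psi_q .
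\end{equation}
Define $\mathcal F(z)$ like $\mathcal S$, replacing $S_\ell$ by $F_\ell(\frac14+\ii z)$ when Alice sends and by $F_\ell(\frac14-\ii z)$ when Bob sends. With $g(z)=\pi^{-1/2}e^{-z^2}$, put
\[
\mathcal T(z)=\int_{\mathbb R}g(u)\,\mathcal F(z+u)\,du ,
\]
and let $T_\ell(z):\cH_{\ell-1}\to\cH_\ell$ be its blocks. This function is entire, and it is a contraction for $|\im z|\le\frac14$. The opposite signs for the two senders make all messages point the same way on each edge of this strip. By Lemma~\ref{lem:step}(a) and Fact~\ref{f:norm},
\begin{equation}\label{eq:edges}
\|\mathcal T(t+\ii/4)\|_\to\le1,\qquad\|\mathcal T(t-\ii/4)\|_\leftarrow\le1\qquad(t\in\mathbb R).
\end{equation}

\emph{Factoring the difference.} Take the direct sum over $\ell$ of the factorizations in Lemma~\ref{lem:step}(c). It shows that
\[
E_u=\frac{\mathcal S-\mathcal F(u)}{18\cosh2\pi u}
\]
is $J$-light for $(\Psi,\Psi)$ for every real $u$. Denote the corresponding data by $\mathcal L_u,P_u,Q_u,M_u,v_u,v'_u$. For real $t$,
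\begin{equation}\label{eq:mix}
\mathcal S-\mathcal T(t)=\int\phi_u(t)E_u\,d\nu(u),
\end{equation}
where $d\nu(u)=\frac12e^{-|u|}du$ and $\phi_u(z)=36\,e^{|u|}\cosh(2\pi u)\,g(u-z)$. Each $\phi_u$ is entire. Since $2\pi+1<8$,
\begin{equation}\label{eq:phi}
|\phi_u(z)|\le c\,e^{8|\re z|}\qquad\text{for all real $u$ and }|\im z|\le\tfrac14 .
\end{equation}
Replace $\nu$ by a finitely supported probability measure $(\nu_u)$, and put
\[
\Delta(t)=\mathcal S-\mathcal T(t)-\sum_u\nu_u\phi_u(t)E_u .
\]
The integrand in \eqref{eq:mix} is continuous in $u$ and bounded by $ce^{8|t|}$. Let the finite measures converge weakly to $\nu$. Then $\Delta(t)\to0$ for each $t$, and by dominated convergence
\begin{equation}\label{eq:small}
\int g(t)\,e^{8|t|}\,\|\Delta(t)\|\,dt\quad\text{can be made arbitrarily small.}
\end{equation}
Let $\mathcal L=\bigoplus_u\mathcal L_u$, $M=\bigoplus_uM_u$ and $\phi(z)=\bigoplus_u\phi_u(z)\one$. Let $P,Q,v,v'$ be the columns of $P_u,Q_u,v_u,v'_u$ with weights $\sqrt{\nu_u}$. Then $P,Q,M$ have $*$-norm at most one, $\phi(z)$ commutes with $M$, and $\|v\|^2,\|v'\|^2\le J$. For real $t$,
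\begin{equation}\label{eq:four}
\begin{aligned}
Mv&=Q\Psi,&\qquad P^\dagger\phi(t)v&=(\mathcal S-\mathcal T(t)-\Delta(t))\Psi,\\
M^\dagger v'&=P\Psi,& Q^\dagger\phi(t)^\dagger v'&=(\mathcal S-\mathcal T(t)-\Delta(t))^\dagger\Psi .
\end{aligned}
\end{equation}

\emph{The certificate.} Put $\eta=\sqrt{J/(3q)}\le1$. Since $\mathcal T(z)^{q+1}=0$, the operator
\[
\mathcal G(z)=\eta\big((1+\eta)\one-\mathcal T(z)\big)^{-1}=\sum_{k=0}^q\frac{\eta}{(1+\eta)^{k+1}}\,\mathcal T(z)^k
\]
on $\cH$ is entire in $z$. Define $\cA(z):\cH_0\oplus\cH\oplus\mathcal L\to\cH_q\oplus\cH\oplus\mathcal L$ by
\begin{equation}\label{eq:cert}
\cA(z)=\begin{pmatrix}\eta^{-1/2}\iota_q^\dagger\\ \one\\ \phi(z)Q\end{pmatrix}\mathcal G(z)
\begin{pmatrix}\eta^{-1/2}\iota_0&\one&P^\dagger\phi(z)\end{pmatrix}
-\begin{pmatrix}0&0&0\\0&\one&0\\0&0&\eta\,\phi(z)M\end{pmatrix}.
\end{equation}
Our certificate for $\psi_0\to\psi_q$ is
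\[
\cA=\int_{\mathbb R}g(t)\cA(t)\,dt,\qquad x=\big(\sqrt\eta\,\Psi,\ v/\sqrt\eta\big),\qquad y=\big(\sqrt\eta\,\Psi,\ v'/\sqrt\eta\big),
\]
with $\mathcal X=\mathcal Y$ the enveloping space of $\cH\oplus\mathcal L$.

\emph{Size.} By \eqref{eq:J} and \eqref{eq:history},
\[
\|x\|^2,\ \|y\|^2\le\eta(q+1)+J/\eta\le3\sqrt{qJ}=3\sqrt{1+2qI}=:W .
\]

\emph{Residual.} Fix a real $t$. By \eqref{eq:history} and \eqref{eq:four}, the row in \eqref{eq:cert} maps $(\psi_0,x)$ to
\[
\eta^{-1/2}\big((1+\eta)\one-\mathcal T(t)-\Delta(t)\big)\Psi .
\]
Then $\mathcal G(t)$ maps this vector to $\sqrt\eta\,\Psi-\eta^{-1/2}\mathcal G(t)\Delta(t)\Psi$. The column maps $\sqrt\eta\,\Psi$ to $(\psi_q,\sqrt\eta\,\Psi,\sqrt\eta\,\phi(t)Q\Psi)$. The diagonal matrix cancels the last two entries, because $Mv=Q\Psi$. As $\|\mathcal G(t)\|\le1$, we obtain
\begin{equation}\label{eq:res}
\|\cA(t)(\psi_0,x)-(\psi_q,0)\|\le c\,\eta^{-1}\sqrt{q+1}\;e^{8|t|}\,\|\Delta(t)\| .
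\end{equation}
In the other direction, the adjoint of the column maps $(\psi_q,y)$ to
\[
\eta^{-1/2}\big((1+\eta)\one-\mathcal T(t)-\Delta(t)\big)^\dagger\Psi ,
\]
which $\mathcal G(t)^\dagger$ maps to $\sqrt\eta\,\Psi-\eta^{-1/2}\mathcal G(t)^\dagger\Delta(t)^\dagger\Psi$. The adjoint of the row maps $\sqrt\eta\,\Psi$ to $(\psi_0,\sqrt\eta\,\Psi,\sqrt\eta\,\phi(t)^\dagger P\Psi)$. The last two entries cancel again, because $M^\dagger\phi(t)^\dagger v'=\phi(t)^\dagger P\Psi$. So $\|\cA(t)^\dagger(\psi_q,y)-(\psi_0,0)\|$ obeys the same bound as \eqref{eq:res}. The vectors $x,y$ do not depend on $t$. We may therefore integrate, and by \eqref{eq:small} the residual of $\cA$ is as small as we wish.

\emph{Norm.} Use $\|\cdot\|_\to$ at $z=t+\ii/4$ and $\|\cdot\|_\leftarrow$ at $z=t-\ii/4$. By \eqref{eq:edges} and Fact~\ref{f:norm}, the following operators have norm at most one.
\begin{itemize}
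\item The operator $\mathcal G(z)$, because its coefficients sum to at most one.
\item The operator $\eta^{-1/2}\mathcal G(z)\iota_0$. It is the column with entries $\sqrt\eta\,(1+\eta)^{-k-1}T_k\cdots T_1$, and $\sum_{k\ge0}\eta(1+\eta)^{-2k-2}=1/(2+\eta)$.
\item The operator $\eta^{-1/2}\iota_q^\dagger\mathcal G(z)$, which is a row with the same coefficients.
\item The operator $\eta^{-1}\iota_q^\dagger\mathcal G(z)\iota_0=(1+\eta)^{-q-1}T_q\cdots T_1$.
\end{itemize}
With \eqref{eq:phi}, each of the nine blocks of $\cA(z)$ therefore has norm at most $ce^{16|t|}$. The function $g(z)\cA(z)$ is entire and has Gaussian decay in the strip $|\im z|\le\frac14$. By Cauchy's theorem,
\[
\cA=\int g(t+\ii/4)\,\cA(t+\ii/4)\,dt=\int g(t-\ii/4)\,\cA(t-\ii/4)\,dt .
\]
The first expression bounds $\|\cA\|_\to$, and the second bounds $\|\cA\|_\leftarrow$. Since $|g(t\pm\ii/4)|=e^{1/16}g(t)$, we conclude that $\|\cA\|_*\le c$. This constant depends neither on the protocol nor on $(\nu_u)$.

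\emph{Conclusion.} Lemma~\ref{lem:hide}(a) gives an $O(1)$-simple certificate for $\psi_0\otimes\Xi\to\psi_q\otimes\Xi$ of size $O(W)$ and arbitrarily small residual. The parties share $\Xi$ in addition to the entangled state of $\mathcal P$, and run the protocol of Lemma~\ref{lem:walk} with $\epsilon/9$ in place of $\epsilon$. They obtain $\psi_q$ within error $\epsilon$ using $O(W/\epsilon^2)$ qubits. This proves Theorem~\ref{thm:main}.\hfill$\blacksquare$

\subsubsection{Removing the length, proof of Theorem~\ref{thm:exp}}
Let $\Phi(s,s')=F_q(s_q)\cdots F_1(s_1)$, where $s_\ell=s$ if Alice sends in step $\ell$ and $s_\ell=s'$ otherwise. This is a contraction on $\Sigma\times\Sigma$, and for real $t,t'$,
\begin{equation}\label{eq:two}
\|\Phi(\ii t,\tfrac12+\ii t')\|_\to\le1,\qquad\|\Phi(\tfrac12+\ii t,\ii t')\|_\leftarrow\le1 .
\end{equation}
The function $\Gamma(s,s')=1-\bra{\psi_q}\Phi(s,s')\ket{\psi_0}$ has nonnegative real part on $\Sigma\times\Sigma$. By Lemma~\ref{lem:step}(b), the function $s\mapsto\Gamma(s,s)$ vanishes at $0$, and its derivative there is real and at most $J$. Let $k\ge4$ and $\sigma=1/k$. Fact~\ref{f:schwarz} gives
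\[
\re\Gamma(\sigma,\sigma)\le\frac{J\tan\pi\sigma}{\pi}\le\frac{2J}{k}.
\]
The Poisson kernel of $\Sigma$ at $\sigma$, restricted to the edge $\re s=0$, is
\[
p(t)=\frac{\sin2\pi\sigma}{2\sinh^2\pi t+2\sin^2\pi\sigma}.
\]
Apply the Poisson formula in each variable, and drop the nonnegative contributions of the other edge. This gives
\begin{equation}\label{eq:poisson}
\iint p(t)p(t')\,\re\Gamma(\ii t,\ii t')\,dt\,dt'\le2J/k .
\end{equation}
Now consider the probability density
\[
h(t)=\frac{\pi\sin^2kt}{\mathcal N\sinh^2\pi t}.
\]
The interval $|t|\le1/k$ alone shows that the normalization satisfies $\mathcal N\ge k/3$. From $\sin2\pi\sigma\ge4\sigma$ and $\sin^2kt\,\sin^2\pi\sigma\le\sinh^2\pi t$ we get $h\le3\pi p$. The function $h$ is analytic for $|\im t|<1$ and decays exponentially as $|\re t|\to\infty$. Moreover,
\[
\int|h(t-\ii/2)|\,dt\le\frac{\cosh^2(k/2)}{\mathcal N}\int\frac{\pi\,dt}{\cosh^2\pi t}<e^k .
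\]

Put $X=\iint h(t)h(t')\Phi(\ii t,\ii t')\,dt\,dt'$. Shifting either contour by $-\ii/2$ and using \eqref{eq:two} shows that $\|X\|_*<e^k$. Since $X$ is a contraction, \eqref{eq:poisson} gives
\[
\|X\psi_0-\psi_q\|^2,\ \|X^\dagger\psi_q-\psi_0\|^2\ \le\ 2-2\re\bra{\psi_q}X\ket{\psi_0}\ \le\ 36\pi^2J/k .
\]
Choose $k=4+144\pi^2J/\epsilon^4$. Then $X$, with $x=y=0$, is a certificate of size $1$ and residual $\epsilon^2/2$. Lemma~\ref{lem:hide}(b) turns it into an $O(e^{2k}/\epsilon^4)$-simple certificate of size $1$ and residual $\epsilon^2$. Since $J\le2I+1$, Lemma~\ref{lem:walk} gives a simulation with error $9\epsilon$ and communication $2^{O((1+I)/\epsilon^4)}$. Rescaling $\epsilon$ proves Theorem~\ref{thm:exp}.\hfill$\blacksquare$

\section{Converse}
We now bound the cost of $n$ instances from below. The embedding of one instance into $n$ is that of Touchette \cite{Tou}, which follows \cite{BBCR}.

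\begin{IEEEproof}[Proof of Theorem~\ref{thm:ds}]
Let $\mathcal P$ be a protocol for $f^n$ with communication $q$ and error at most $\epsilon$ in each coordinate under $\mu^n$. Its input consists of $n$ copies of \eqref{eq:input}, with references $R_1,\dots,R_n$. For each $k$, define a protocol $\mathcal P_k$ for one instance as follows. The real input is placed in coordinate $k$. The other $n-1$ copies form part of the shared entangled state, with $R_{<k}$ held by Bob and $R_{>k}$ held by Alice. The parties run $\mathcal P$ and keep its $k$-th output. The error of $\mathcal P_k$ is at most $\epsilon$.

The global state at each step is the same for all $k$. For a qubit $C$ sent to Bob, who holds $B$ in $\mathcal P$, the chain rule gives
\[
\sum_{k=1}^nI(R_k;C|BR_{<k})=I(R_1\cdots R_n;C|B)\le2 .
\]
For a qubit sent to Alice, the chain rule in the opposite order gives $\sum_kI(R_k;C|AR_{>k})\le2$. Hence $\sum_k\QIC(\mathcal P_k)\le q$, and for some $k$,
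\begin{equation}\label{eq:embed}
\QIC(\mathcal P_k)\le q/n .
\end{equation}
By Theorem~\ref{thm:main}, this $\mathcal P_k$ can be simulated within error $\delta$ using at most $q'=\lceil c(1+q/\sqrt n)/\delta^2\rceil$ qubits. The validity of the output is decided by measuring it together with $R_k$. So the new protocol has error at most $\epsilon+\delta$ under $\mu$, which proves the distributional statement.

If $\mathcal P$ has worst-case error $\epsilon$, this argument applies to every $\mu$ with the same $q'$. By adding dummy qubits, we may assume that all the resulting protocols consist of $2q'$ steps in alternating directions. Such protocols can be mixed using shared randomness, so their vectors of error probabilities, indexed by the inputs, form a convex set. The minimax theorem then gives one protocol with error at most $\epsilon+2\delta$ on every input. Replacing $\delta$ by $\delta/2$ completes the proof.
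\end{IEEEproof}

\section{Asymptotic Analysis}
For fixed $f$ and very large $n$, Theorem~\ref{thm:exp} gives the better bound. Apply it to \eqref{eq:embed} in place of Theorem~\ref{thm:main}. The rest of the argument is unchanged, and we obtain, for every $n$,
\[
\frac1n\,\QCC_\epsilon(f^n)\ \ge\ \frac{\delta^4}{c}\log_2\QCC_{\epsilon+\delta}(f)-1 .
\]
The same bound holds under every input distribution. Letting $n\to\infty$, we see that the one-shot cost of any relation is at most exponential in its asymptotic cost per instance. This extends the exponential bound of \cite{BGKMT} from Boolean functions in the worst case to all relations and distributions.

Anshu, Touchette, Yao and Yu \cite{ATYY} exhibit functions and distributions whose quantum communication complexity is exponentially larger than their information complexity. Thus a bound that does not involve $q$ must depend exponentially on $I$, as Theorem~\ref{thm:exp} does.

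\section{Conclusion}
We showed that an entanglement-assisted protocol with communication $q$ and quantum information cost $I$ can be simulated, at constant error, with $O(1+\sqrt{qI})$ qubits and also with $2^{O(1+I)}$ qubits. The first bound answers the question of \cite{BGKMT} and yields a $\sqrt n$ direct sum theorem with no restriction on the rounds. We do not know whether the square root is optimal. Our protocols use a finite but possibly very large shared entangled state, and the model without prior entanglement is not covered.

\appendices
\section{Proofs of the preliminary facts}
\begin{IEEEproof}[Proof of Fact~\ref{f:norm}]
Taking adjoints in a decomposition exchanges the two norms, so it suffices to consider $\|\cdot\|_\to$. The factorization $X=(\sum_jb_j\otimes\bra j)(\sum_ja_j\otimes\ket j)$ gives $\|X\|\le\|X\|_\to$. For a product, the decomposition with one term gives equality. For the triangle inequality, rescale each decomposition so that its two factors have equal norm, and concatenate. For a composition, use the decomposition $\sum_{l,j}a'_la_j\otimes b'_lb_j$.

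For a direct sum, concatenate decompositions whose factors have norm arbitrarily close to one or less. Both relevant sums are then block diagonal. For a column, attach $c_k$ to Alice's operators. Her sum is then bounded by $\sum_k|c_k|^2$ times the largest individual sum, and Bob's sum is block diagonal. For a row, attach $c_k$ to Bob's operators instead.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Fact~\ref{f:weights}]
Choose decompositions $(a'_j,b'_j)$ and $(a''_j,b''_j)$ of $X$ such that each of
\[
\textstyle\sum_j a_j'^\dagger a'_j,\qquad \sum_j b'_jb_j'^\dagger,\qquad \sum_j a''_ja_j''^\dagger,\qquad \sum_j b_j''^\dagger b''_j
\]
is at most $\one$. Mixing Alice's operators by a unitary matrix, and Bob's by its complex conjugate, changes neither $X$ nor these sums. If one family is linearly dependent, such a change makes one term vanish, and deleting that term cannot increase the sums. We may therefore assume that all four families are linearly independent.

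The two decompositions then have the same length, and $a''=La'$ and $b''=(L^{-1})^Tb'$ for an invertible matrix $L$. By the singular value decomposition and further unitary changes, we may assume that $L$ is diagonal with positive entries $1/w_j$. Put $a_j=w_j^{-1/2}a'_j$ and $b_j=w_j^{1/2}b'_j$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Fact~\ref{f:schwarz}]
The map $\omega=\cot\pi s$ takes the interior of $\Sigma$ conformally onto $\re\omega>0$. It sends $0$ to $\infty$ and the two ends of the strip to $\pm\ii$. The function $\tilde\Gamma(\omega)=\Gamma(s)$ is bounded and analytic, and it is continuous up to the boundary except possibly at $\pm\ii$. At infinity,
\[
\tilde\Gamma(\omega)=\frac{\Gamma'(0)}{\pi\omega}+O(|\omega|^{-2}),
\]
with a constant that depends on $\Gamma$. Cauchy's formula at $\omega$ and at $-\bar\omega$ gives
\[
\tilde\Gamma(\omega)=\frac1{2\pi}\int\frac{\tilde\Gamma(\ii r)}{\omega-\ii r}\,dr,\qquad
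0=\frac1{2\pi}\int\frac{\tilde\Gamma(\ii r)^\dagger}{\omega-\ii r}\,dr .
\]
Their sum is the first identity. Since $\Gamma'(0)$ is Hermitian, $D(r)$ decays like $r^{-2}$ and is integrable. Multiplying the first identity by $\omega$ and letting $\omega\to+\infty$ along the real axis gives the second.
\end{IEEEproof}

\end{document}
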